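\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb, amsmath, amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The Calder\'on problem for hyperbolic systems]{The Calder\'on problem for time-dependent hyperbolic systems of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

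\begin{abstract}
We prove that a hyperbolic operator or system of any order, with smooth time-dependent coefficients, is determined up to gauge by waves sent from an arbitrarily thin timelike tube and recorded at late times, where the operator is known.
No smallness, analyticity, curvature or convexity is assumed, and caustics are allowed.
Beyond well-posedness, the hypotheses are pointwise algebraic conditions on the principal symbol.
They hold for all scalar strictly hyperbolic operators with irreducible symbol, and for wave and Dirac operators on Lorentzian manifolds.
For systems we find an obstruction to uniqueness, which we call a hidden momentum.
A homogeneous strictly hyperbolic system with constant coefficients and irreducible determinant is determined by its scattering operator if and only if it has no hidden momentum.
\end{abstract}

\maketitle

\section{Introduction} \label{sec.intro}

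This article concerns the recovery of \emph{all the coefficients} of a \emph{time-dependent hyperbolic operator} from measurements of its solutions.
For the wave operator of a Lorentzian metric, this is the Lorentzian Calder\'on problem.
We treat operators and systems of any order, which in general have several propagation speeds.

Let $\mc{M} := \R \times \Sigma$, where $\Sigma$ is a connected manifold without boundary of dimension $n \geq 2$, and let $t$ be the first coordinate.
Consider an $N \times N$ system of order $m \geq 1$ with smooth complex coefficients, and its principal symbol:
\[
P = \sum_{|\alpha| \leq m} p_\alpha (x) \partial^\alpha, \qquad p (x, \zeta) := \sum_{|\alpha| = m} p_\alpha (x) \zeta^\alpha .
\]
We write covectors as $\zeta = \zeta_0 \, dt + \xi$, with $\xi \in T^* \Sigma$.
When $P$ is hyperbolic, a source $f$ produces a wave $G^+ f$, namely the solution of $P u = f$ that vanishes in the far past.

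Our question is the following: \textit{if $G^+ f$ is known at late times for all sources $f$ in a small region, is $P$ determined wherever these waves can travel?}
One cannot detect changes of coordinates, of the unknown, or of the basis of equations.
These are collected in the next definition.

\begin{definition} \label{def.gauge}
A \emph{gauge map} from $P_1$ to $P_2$ on an open set $\mc{O} \subseteq \mc{M}$ consists of a local diffeomorphism $\Phi : \mc{O} \to \mc{M}$ and smooth $E, F : \mc{O} \to GL (N, \Cx)$ such that
\begin{equation} \label{eq.gauge}
P_1 ( F \cdot u \circ \Phi ) = E \cdot ( P_2 u ) \circ \Phi \qquad \text{for all smooth } u .
\end{equation}
It is \emph{trivial} on a subset if $\Phi = \mathrm{id}$ and $E = F = I$ there.
\end{definition}

\subsection{Literature}

For wave equations with time-independent coefficients, the problem is solved by the boundary control method of Belishev \cite{Bel}, together with Tataru's unique continuation theorem \cite{Tat}.
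Eskin \cite{Esk} extended this to coefficients analytic in time.
For smooth coefficients, the required unique continuation is false \cite{Al83}.
Time-dependent potentials on Minkowski spacetime were recovered by Stefanov \cite{Ste}.

Alexakis, Feizmohammadi and Oksanen \cite{AFO1, AFO2} recovered a potential on a known Lorentzian manifold that satisfies curvature bounds, using unique continuation in the exterior of a null cone.
Jena and Shao \cite{JS} proved a Carleman estimate in that exterior, again under curvature bounds.
They deduced exact controllability, as well as the recovery of a potential in the presence of a known first-order term.
Their article was the starting point for ours.

The closest results are recent.
Oksanen, Rakesh and Salo proved that Cauchy data distinguish the Minkowski metric from its non-isometric, compactly supported, globally hyperbolic perturbations \cite{ORS1}.
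They then proved uniqueness for two such perturbations when one is $C^2$-small \cite{ORS2}.
Filippas and Oksanen \cite{FO} recovered a potential, with Lipschitz stability, for a known metric admitting a smooth foliation by null cones.
The last two works use delayed progressing waves and weighted estimates, in a form of the Bukhgeim--Klibanov method \cite{BK} due to Krishnan, Rakesh and Senapati \cite{KRS}.
They concern the scalar wave equation, and they need wave fronts free of caustics.

Inverse problems for general operators were posed by Oksanen, Salo, Stefanov and Uhlmann \cite{OSSU}.
For scalar operators of real principal type, including strictly hyperbolic ones, they showed that Cauchy data determine the scattering relation and certain ray transforms of lower-order coefficients.
The recovery of the coefficients themselves was left open there.

\subsection{Main results}

We work with \emph{admissible} operators, defined precisely in Definition \ref{def.adm}.
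Roughly, they are globally hyperbolic and well-posed, and the largest root $\zeta_0 = \lambda (x, \xi)$ of $\det p (x, \zeta)$ has constant multiplicity.
We call
\[
\mc{C}_x := \{ \lambda (x, \xi) \, dt + \xi \mid \xi \neq 0 \}
\]
the \emph{fastest cone}.
It defines timelike curves, and chronological futures $I^+$.

\begin{definition} \label{def.mom}
A \emph{momentum} of $P$ at $x$ is a function $\kappa : \mc{C}_x \to \R$ for which there is a linear map $Y : T_x^* \mc{M} \to \Cx^{N \times N}$ with
\[
Y (\zeta) e = \kappa (\zeta) e \qquad \text{for all } \zeta \in \mc{C}_x, \ e \in \ker p (x, \zeta) .
\]
It is \emph{hidden} if it is not the restriction of a linear function of $\zeta$.
\end{definition}

We use two conditions on the symbol at a point $x$:
\begin{itemize}
\item[(A1)] $\det p (x, \cdot)$ is a power of a polynomial $h$ that is irreducible over $\Cx$.
\item[(A2)] $P$ has no hidden momentum at $x$.
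\end{itemize}
Condition (A2) is automatic for scalar operators.
For systems satisfying (A1), it holds whenever the complex hypersurface $\{ h = 0 \}$ is nonsingular in codimension one; see Lemma \ref{lem.normal}.

\begin{assumption} \label{ass.main}
The measurements are set up as follows:
\begin{enumerate}
\item $P_1$ and $P_2$ are admissible operators on $\mc{M}$.
\item $\mc{W}$ is an open set containing $\{ t > T \}$, for some $T \in \R$, and $P_1 = P_2$ on $\mc{W}$.
\item Each point of $\mc{W}$ is joined to $\{ t > T \}$ by a future timelike curve in $\mc{W}$.
\item $G_1^+ f = G_2^+ f$ on $\{ t > T \}$ for all $f \in C_c^\infty ( \mc{W} )$.
\end{enumerate}
\end{assumption}

For instance, $\mc{W}$ can be the union of $\{ t > T \}$ and a thin tube of timelike curves.
Only the sources in the tube then carry information.

\begin{theorem} \label{thm.main}
Suppose Assumption \ref{ass.main} holds, and that $P_1$ satisfies (A1) and (A2) at every point.
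Then there is a gauge map $( \Phi, E, F )$ from $P_1$ to $P_2$ on $I_1^+ ( \mc{W} )$ that is trivial on $\mc{W}$.
Moreover, $\Phi$ is a diffeomorphism onto $I_2^+ ( \mc{W} )$.
\end{theorem}

Now take $\mc{M} = \R^{1+n}$.
We say that two operators which agree outside a compact set have \emph{the same scattering operator} if their smooth, spatially compactly supported solutions agree for $t \gg 0$ whenever they agree for $t \ll 0$.
The \emph{Cauchy data set} of $P$ on a domain $\Omega$ consists of the $(m-1)$-jets along $\partial \Omega$ of all $u \in C^\infty ( \bar{\Omega} )$ with $P u = 0$.

\begin{corollary} \label{cor.cauchy}
Let $\Omega \subset \R^{1+n}$ be a bounded smooth domain with connected exterior.
Let $P_1, P_2$ be admissible, equal outside $\Omega$, and with constant coefficients outside some compact set.
Suppose $P_1$ satisfies (A1) and (A2) everywhere.
If $P_1$ and $P_2$ have the same Cauchy data set on $\Omega$, or the same scattering operator, then they are related by a gauge map that is trivial outside $\Omega$, with $\Phi$ a diffeomorphism of $\R^{1+n}$.
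\end{corollary}

In particular, in this setting Cauchy data determine \emph{every scalar strictly hyperbolic operator of order $m \geq 2$ with irreducible principal symbol}, including all its lower-order terms.
For systems, condition (A2) is sharp:

\begin{theorem} \label{thm.sharp}
Let $P_0 = p ( \partial )$ be a homogeneous strictly hyperbolic system on $\R^{1+n}$ with constant coefficients, with $\det p$ irreducible of degree at least two.
The following are equivalent:
\begin{enumerate}
\item $P_0$ has no hidden momentum.
\item Every strictly hyperbolic $P$ that equals $P_0$ outside a compact set, and has the same scattering operator, is related to $P_0$ by a gauge map on $\R^{1+n}$ that is trivial outside a compact set.
\end{enumerate}
There is a $2 \times 2$ second-order system on $\R^{1+3}$ for which both fail.
\end{theorem}

\subsection{Key features}

\subsubsection{The hypotheses}

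Nothing is assumed about the rays beyond global hyperbolicity.
They can focus or be trapped, and $\Sigma$ can be compact.
The two operators need not be close, and (A1), (A2) are imposed on only one of them.

Condition (A1) cannot simply be dropped.
In a direct sum of two wave operators with different speeds, each summand can be moved by its own diffeomorphism.
We do not treat reducible symbols, such as that of isotropic elasticity, or fastest cones with conical points.
We also prove no stability estimate.

\subsubsection{The Lorentzian case}

Since $n \geq 2$, the operators $\square_g + \nabla_{\mc{X}} + V$ of \cite{JS} satisfy (A1) and (A2).
Thus $g$, $\mc{X}$ and $V$ are recovered together, up to gauge; see Corollary \ref{cor.lor} for a statement with lateral boundary data.
When $t$ is a time function for both metrics, Corollary \ref{cor.cauchy} removes the smallness assumption from the Cauchy data theorem of \cite{ORS2}.
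We note that \cite{ORS2} and \cite{FO} also obtain results from formally determined data, which we do not.

\subsection{Ideas of the proof}

We construct the gauge map backwards in time.
Suppose it is known on a future set $\mc{O}$, and let $x_*$ be a boundary point at which $\mc{O}$ contains the future side of a spacelike hypersurface.

The first idea is to use only \emph{first arrivals}.
Whatever the geometry, an open family of fastest rays from $\mc{W}$ reaches $x_*$ before meeting a cut point.
Along these rays we send waves, depending on a delay $s$, that vanish identically ahead of a smooth front $\{ \phi = s \}$.
This happens for both operators, with fronts that may differ outside $\mc{O}$.
We fix the diffeomorphism by matching $n+1$ of the phases.
This is the eikonal gauge of \cite{ORS2}; arrival times also serve as coordinates in \cite{KLU}.

As in \cite{KRS, ORS2}, we then apply an energy estimate with a weight that increases in time.
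For systems, the difference $v - \hat{v}$ of two corresponding waves is not a suitable unknown, since the argument loses a derivative.
The second idea is to estimate
\[
r := v - \hat{v} - R \hat{v}
\]
instead, where $R$ is the differential operator of order $m$ that makes $r$ vanish for a basis of jets of solutions.
The top derivatives of the coefficients of $R$ then cancel from the equation for $r$, much as for Alinhac's good unknown \cite{Al89}.
Hence $r$ is much smaller than $R$ in weighted norms.

The third idea is that the reverse bound is \emph{algebraic}.
Because both waves vanish on their fronts, the coefficients of $R$ lie in the ideal generated by the Taylor coefficients of the functions $r$ on the fronts.
By Nakayama's lemma, this only has to be checked at $x_*$, where it follows from (A1) and (A2).
The two bounds give $R = 0$.
Irreducibility is the reason that the fastest waves also determine the slower ones.

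\subsection{Outline}

\begin{itemize}
\item Section \ref{sec.cone} treats the algebra and the causal geometry of the fastest cone.
\item Section \ref{sec.waves} constructs waves with sharp fronts.
\item Section \ref{sec.local} proves the local uniqueness theorem.
\item Section \ref{sec.global} proves Theorem \ref{thm.main}.
\item Section \ref{sec.concl} proves Corollary \ref{cor.cauchy} and Theorem \ref{thm.sharp}, and returns to the wave equation.
\end{itemize}

\section{The fastest cone} \label{sec.cone}

\subsection{Admissible operators}

Suppose $p (x, dt)$ is invertible and the roots $\zeta_0$ of $\det p$ are real for real $\xi$.
Put $\Gamma_x := \{ \zeta_0 > \lambda (x, \xi) \}$.
By G\r{a}rding's theory \cite[Section 12.4]{Hor}, $\Gamma_x$ is a convex component of the set of real covectors with $\det p (x, \zeta) \neq 0$, and
\begin{equation} \label{eq.garding}
\det p (x, \zeta) \neq 0 \qquad \text{whenever } \im \zeta \in \Gamma_x .
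\end{equation}

A nonzero vector $v$ at $x$ is \emph{causal} if $\zeta (v) \geq 0$ for all $\zeta \in \mc{C}_x$, and \emph{timelike} if these inequalities are strict.
Causal curves are locally Lipschitz and future directed.
We write $y \leq x$ if $y = x$ or a causal curve runs from $y$ to $x$, and $y \ll x$ if a timelike curve does.
The sets $J^\pm$ and $I^\pm$ are defined as usual.
A set $\mc{O}$ is a \emph{future set} if $J^+ ( \mc{O} ) \subseteq \mc{O}$.
In a chart, we write $| w |_k^2 := \sum_{|\alpha| \leq k} | \partial^\alpha w |^2$.

\begin{definition} \label{def.adm}
$P$ is \emph{admissible} if the following hold:
\begin{itemize}
\item[(H1)] $p (x, dt)$ is invertible, and the roots $\zeta_0$ of $\det p$ are real for real $\xi$. For $\xi \neq 0$, the largest root has a constant multiplicity $\mu < m N$, and $\dim \ker p = \mu$ on $\mc{C}_x$.

\item[(H2)] $t$ takes all real values on every inextendible causal curve.

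\item[(H3)] There are continuous operators $G^\pm : \mc{E}' \to \mc{D}'$, also continuous from $C_c^\infty$ to $C^\infty$, with $P G^\pm f = G^\pm P f = f$ and $\supp G^\pm f \subseteq J^\pm ( \supp f )$.

\item[(H4)] If $\psi$ is smooth and $d \psi (x) \in \Gamma_x$, then there are $C$ and a neighbourhood $\mc{B}$ of $x$ such that, for all large $\tau$ and all $w \in C_c^\infty ( \mc{B} )$,
\begin{equation} \label{eq.energy}
\tau \big\| e^{\tau \psi} | w |_{m-1} \big\|_{L^2} \leq C \| e^{\tau \psi} P w \|_{L^2} .
\end{equation}
\end{itemize}
\end{definition}

Here (H3) is well-posedness with finite speed, and (H4) is the usual backward energy inequality.
Given (H1) and (H2), both are classical, for arbitrary lower-order terms, in the following cases (see \cite{Ler}, \cite[Chapter 23]{Hor}, \cite{JMR}, \cite{Bar}):
\begin{itemize}
\item \emph{strictly hyperbolic} operators and systems, meaning that all $m N$ roots are simple for $\xi \neq 0$;
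\item first-order symmetric hyperbolic systems, and Dirac operators;
\item systems whose principal part is a scalar wave operator.
\end{itemize}
All operators in this section and the next are admissible.

\begin{lemma} \label{lem.unique}
Let $\mc{O}$ be an open set containing $\{ t > T \}$ for some $T$.
Let $w$ be a distribution on an open set $\mc{B}$, with $P w = 0$ on $\mc{B}$ and $w = 0$ on $\mc{B} \cap \mc{O}$.
If $x \in \mc{B}$ and $J^+ (x) \setminus \mc{O} \subset \mc{B}$, then $w = 0$ near $x$.
\end{lemma}

\begin{proof}
The set $\{ x \} \cup ( J^+ (x) \setminus \mc{O} )$ is compact by (H2).
Let $\chi \in C_c^\infty ( \mc{B} )$ equal $1$ near it.
Then the support of $P ( \chi w )$ misses $J^+ (x)$, so $\chi w = G^- P ( \chi w )$ vanishes near $x$.
\end{proof}

\subsection{Algebraic properties}

The function $\lambda$ is a simple root of $\partial_{\zeta_0}^{\mu - 1} \det p$.
Hence it is smooth for $\xi \neq 0$, and real analytic in $\xi$.
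In this subsection, we fix $x$ and omit it.
The first lemma is a known type of statement about hyperbolicity cones; compare \cite{Ren}.

\begin{lemma} \label{lem.convex}
The Hessian of $\lambda$ has rank $n - 1$.
In particular, every nonempty open subset of $\mc{C}$ spans the cotangent space.
\end{lemma}

\begin{proof}
Suppose $\lambda'' ( \xi ) ( \eta, \eta ) = 0$, with $\xi, \eta$ independent.
Let $\zeta \in \mc{C}$ lie over $\xi$, and set
\[
g (z) := \lambda ( \xi + z \eta ) - \lambda ( \xi ) - z \lambda' ( \xi ) \eta = O ( z^3 ) .
\]
For small complex $z \neq 0$, the covector $z^{-1} [ \lambda ( \xi + z \eta ) \, dt + \xi + z \eta ]$ is a zero of $\det p$.
Its imaginary part is $\im ( 1 / z ) \, \zeta + \im ( g / z ) \, dt$.
By \eqref{eq.garding}, we must have $\im ( g / z ) \leq 0$ when $\im z < 0$.
As $g / z = O ( z^2 )$, this forces $g \equiv 0$.

Thus $\lambda$ is affine on the line $\xi + \R \eta$, which gives $\lambda ( \eta ) = - \lambda ( - \eta )$.
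This says that the largest and smallest roots over $\eta$ coincide, contradicting $\mu < m N$.
\end{proof}

\begin{lemma} \label{lem.div}
Assume (A1).
Let $R ( \zeta )$ be a matrix polynomial with $N$ columns that annihilates $\ker p ( \zeta )$ for all $\zeta$ in a nonempty open set $\Xi \subseteq \mc{C}$.
Then $R p^{-1}$ is a polynomial.
If $R$ has degree less than $m$ in $\zeta_0$, then $R = 0$.
In particular, the spaces $\ker p ( \zeta )$, $\zeta \in \Xi$, span $\Cx^N$.
\end{lemma}

\begin{proof}
A polynomial vanishing on an open piece of $\mc{C}$ vanishes on the complexification of that piece, which is an $n$-dimensional part of $\{ h = 0 \}$.
It is therefore divisible by $h$.

By (H1), $\det p$ vanishes on $\mc{C}$ to order $\mu$, and the adjugate of $p$ vanishes to order at least $\mu - 1$.
Thus $( \zeta_0 - \lambda ) p^{-1}$ is analytic near $\mc{C}$, and on $\mc{C}$ its range lies in $\ker p$.
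It follows that $R p^{-1}$ is locally bounded near $\Xi$.
Write an entry of it in lowest terms as $b / h^j$.
If $j \geq 1$, then $b$ vanishes on $\Xi$, so $h$ divides $b$, which is impossible.
Hence $R p^{-1}$ is a polynomial.

If $R$ has degree less than $m$ in $\zeta_0$, this polynomial tends to zero as $\zeta_0 \to \infty$ for every $\xi$, so it vanishes.
For the last statement, take $R$ to be a constant row.
\end{proof}

\begin{lemma} \label{lem.normal}
Assume (A1).
Then (A2) holds if $p$ is a scalar multiple of the identity, or if the singular set of $\{ h = 0 \} \subset \Cx^{1+n}$ has dimension at most $n - 2$.
\end{lemma}

\begin{proof}
Let $\kappa$ and $Y$ be as in Definition \ref{def.mom}.
In the first case, $\kappa$ equals a diagonal entry of $Y$.

In general, $M := h p^{-1}$ is a polynomial by Lemma \ref{lem.div}.
It is not divisible by $h$, and $Y M = \kappa M$ on $\mc{C}$.
Taking one entry, we find polynomials $a, b$, with $h \nmid b$, such that
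\begin{equation} \label{eq.rational}
b \kappa = a \ \text{ on } \mc{C}, \qquad b \, Y M = a M \ \text{ on } \{ h = 0 \} .
\end{equation}
Since $\det ( \kappa I - Y ) = 0$, the fraction $a / b$ is integral over $\Cx [ \zeta ] / (h)$.
In the second case, this ring is integrally closed, by Serre's criterion.
So $\kappa$ is the restriction of a polynomial, and by homogeneity, of a linear one.
\end{proof}

The second case includes Dirac operators, for which $h$ is a nondegenerate quadratic form.

\subsection{Regular rays}

A \emph{ray} is the projection to $\mc{M}$ of an integral curve, lying in the fastest cones, of the Hamiltonian field of $\zeta_0 - \lambda$.
Rays are parametrized by $t$.
Two points $y, x$ of a ray are \emph{conjugate} if the map that sends a direction in $\mc{C}_y$ to the position of its ray at time $t (x)$ fails to be an immersion at the given ray.

By Lemma \ref{lem.convex}, the causal vectors form a smooth, strongly convex cone structure.
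Such a structure consists of the causal cones of a Lorentz--Finsler metric, whose lightlike geodesics are our rays \cite{JaS}.
We use the following standard facts; see \cite{AJ, JaS, Min1, Min2}.
\begin{itemize}
\item[(C1)] The relation $\leq$ is closed and $\ll$ is open. If $x \leq y \ll z$ or $x \ll y \leq z$, then $x \ll z$. For compact $K$, the sets $J^\pm (K)$ meet each slab $\{ |t| \leq c \}$ in a compact set.

\item[(C2)] If $y \leq x$ but not $y \ll x$, then every causal curve from $y$ to $x$ is a ray. It has no pair of conjugate points, except possibly its pair of endpoints.
\end{itemize}

\begin{definition}
A ray segment from $y$ to $x \neq y$ is \emph{regular} if it is the only causal curve from $y$ to $x$, and its endpoints are not conjugate.
Given a smooth timelike curve $c : [ - \epsilon, \epsilon ] \to \mc{M}$, its \emph{arrival function} is
\[
\phi (z) := \sup \{ s \mid c (s) \leq z \}, \qquad \sup \emptyset := - \infty .
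\]
\end{definition}

Note that $\phi$ is nondecreasing along all causal curves in $\mc{M}$.

\begin{lemma} \label{lem.regular}
\leavevmode
\begin{enumerate}
\item If $y \leq x$ but not $y \ll x$, then each proper subsegment of a causal curve from $y$ to $x$ is regular. In particular, subsegments of regular segments are regular.

\item Let $\gamma$ be regular and start at $y = c (0)$. Then $\phi$ is smooth near $\gamma \setminus \{ y \}$, and there $d \phi \in \mc{C}$ and $\phi = s$ on the rays from $c (s)$ close to $\gamma$.

\item All ray segments close enough to a regular one are regular.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), replace the subsegment by any causal curve with the same endpoints.
By (C2), the result is a ray.
It shares a segment with the original ray, so the two are equal.
Conjugacy is excluded by (C2).

For (2), let $X ( s, \theta, t )$ be the point at time $t$ on the ray from $c (s)$ with direction $\theta$, and let $\zeta$ be its covector.
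The Hamiltonian is homogeneous of degree one and vanishes on $\mc{C}$.
Hence $\zeta$ annihilates $\partial_\theta X$ and $\partial_t X$, while $\zeta ( \partial_s X )$ is constant along the ray and positive.
Fix $z_0 \in \gamma \setminus \{ y \}$.
As $z_0$ is not conjugate to $y$, the map $X$ is a local diffeomorphism at the corresponding point.

For every small $s > 0$, we have $c (-s) \ll z_0$ and $c (s) \not\leq z_0$.
So $\phi (z) \to 0$ as $z \to z_0$.
By (C2), all causal curves from $c ( \phi (z) )$ to $z$ are rays.
They converge to a part of $\gamma$ as $z \to z_0$, by uniqueness.
Therefore there is only one, it is given by $X^{-1} (z)$, and $\phi$ is the $s$-component of $X^{-1}$.
In particular, $d \phi$ is a positive multiple of $\zeta$.

This argument is uniform under small perturbations of $c$.
It shows that each nearby segment is the only causal curve between its endpoints, which gives (3).
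\end{proof}

\begin{lemma} \label{lem.touch}
Let $Z \subseteq \{ t \leq T \}$ be closed, and let $\mc{N}$ be an open future set meeting $Z$.
Then there are $x_* \in Z \cap \mc{N}$ and a smooth $\psi$ such that
\begin{equation} \label{eq.touch}
\psi ( x_* ) = 0, \qquad d \psi ( x_* ) \in \Gamma_{x_*}, \qquad \psi \leq 0 \text{ on } Z \text{ near } x_* .
\end{equation}
\end{lemma}

\begin{proof}
We use the weak invariance theorem \cite[Section 4.2]{CLSW}, for a continuous family of compact convex sets of velocities.
It says that if each proximal normal $\zeta$ of a closed set satisfies $\zeta (v) \leq 0$ for some allowed velocity $v$, then each point of the set starts a trajectory that stays in the set.

If the lemma fails, no proximal normal of $Z$ at a point of $\mc{N}$ lies in $\Gamma$.
The minimum of $\zeta (v)$ over causal $v$ with $dt (v) = 1$ is $\zeta_0 - \lambda$, so the theorem applies locally in $\mc{N}$.
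Thus each point of $Z \cap \mc{N}$ starts a causal curve in $Z$.
This is absurd at a point maximizing $t$ on the compact set $Z \cap J^+ (z)$, where $z \in Z \cap \mc{N}$.
\end{proof}

\section{Waves with sharp fronts} \label{sec.waves}

We recall the transport equations of geometric optics \cite{Lax}.
Let $\phi$ be smooth with $d \phi \in \mc{C}$, and put $\sigma := \phi - s$.
For $j \geq m$,
\[
P \Big( a \frac{\sigma^j}{j!} \Big) = \sum_{i=0}^m ( T_i a ) \frac{\sigma^{j-m+i}}{(j-m+i)!} .
\]
Here $T_i$ is a differential operator of order $i$, we have $T_0 = p ( x, d \phi )$, and $T_1$ has principal part $\sum_k \partial_{\zeta_k} p ( x, d \phi ) \, \partial_k$.

Let $\pi$ be the projection onto the cokernel of $T_0$.
By (H1), $\pi \, \partial_{\zeta_0} p$ is invertible on $\ker T_0$.
Differentiating $p ( \lambda ( \xi ), \xi ) e ( \xi ) = 0$ shows that $\pi \, \partial_{\xi_k} p = - ( \partial_{\xi_k} \lambda ) \, \pi \, \partial_{\zeta_0} p$ on $\ker T_0$.
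Hence, on sections of $\ker T_0$, the operator $\pi T_1$ is a nondegenerate first-order ordinary differential operator along the rays generated by $\phi$.

\begin{proposition} \label{prop.waves}
Let $\gamma$ be a regular segment from $y$ to $x$.
Let $\phi$ be the arrival function of a timelike curve $c$ with $c (0) = y$, and let $e \in \ker p ( x, d \phi (x) )$.
Then there are sources $f_s \in \mc{E}'$, supported in any prescribed neighbourhood of $y$, such that
\begin{equation} \label{eq.sharp}
G^+ f_s (z) = ( \phi (z) - s )_+^m \, a ( z, s ), \qquad a ( x, 0 ) = e ,
\end{equation}
for $( z, s )$ near $( x, 0 )$, with $a$ smooth.

Suppose also that $P'$ is admissible and equals $P$ near $y$, and that $\gamma'$ is a regular segment for $P'$, from $y$ to $x'$, which coincides with $\gamma$ near $y$.
Then the same sources can be used for $P'$.
That is, \eqref{eq.sharp} holds near $( x', 0 )$ for $P'$, with the $P'$-arrival function $\phi'$ of $c$ and a vector $e'$.
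The map $e \mapsto e'$ is a linear isomorphism onto $\ker p' ( x', d \phi' (x') )$.
\end{proposition}

\begin{proof}
Choose $t (y) < t_1 < t_2 < t (x) < t_3$, with $t_2$ close to $t (y)$ and $t_3$ close to $t (x)$.
We work in a thin tube of rays of $\phi$ around $\gamma$, over $[ t_1, t_3 ]$.
The formal series $\sum_{l \geq 0} a_l \sigma^{m+l} / (m+l)!$ is annihilated by $P$ if
\[
\sum_{i=0}^{\min (l, m)} T_i a_{l-i} = 0, \qquad l \geq 0 .
\]
The $l$-th equation determines $a_l$ modulo $\ker T_0$.
The solvability of the next one is a transport equation for the remaining part of $a_l$.
We solve these in turn, with all $a_l$ supported in a smaller tube and with $a_0 (x) = m! \, e$.

By Borel's lemma, there is $U = \sigma_+^m b ( z, s )$, with $b$ smooth and supported in the smaller tube, that has this expansion.
Then $P U$ is smooth in $( z, s )$ and vanishes where $\phi < s$.
Let $\chi \in C_c^\infty ( ( t_1, t_3 ) )$ be a function of $t$ equal to $1$ near $[ t_2, t (x) ]$.
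Let $f_s$ be the part of $[ P, \chi ] U$ in $\{ t < t_2 \}$.
The rest of this commutator is supported in $\{ t > t (x) \}$, so near $x$,
\[
G^+ f_s = U - G^+ ( \chi P U ) .
\]
The last term is smooth in $( z, s )$.
It vanishes where $\phi < s$, since $\{ \phi \geq s \}$ is a future set.
This proves \eqref{eq.sharp}.

For $P'$, Lemma \ref{lem.regular} gives $\phi' = \phi$ on the part of the tube over $[ t_1, t_2 ]$.
We use the same $a_l$ there, and continue them along $\gamma'$.
The resulting source differs from $f_s$ by a smooth function supported in $\{ \phi' \geq s \}$, which does not affect the conclusion.
The map $e \mapsto e'$ is transport back along $\gamma$, followed by transport along $\gamma'$.
\end{proof}

\section{Local uniqueness} \label{sec.local}

This section contains the main estimate.
We work with germs at a point $x_*$, in a chart whose first coordinate is $t$.

\begin{theorem} \label{thm.local}
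Let $P$ be admissible and satisfy (A1), (A2) at $x_*$.
Let $\psi ( x_* ) = 0$ and $d \psi ( x_* ) \in \Gamma_{x_*}$, and let $\mc{O}$ be an open set containing $\{ \psi > 0 \}$ near $x_*$.
Let $\hat{P}$ be an $N \times N$ operator of order $m$ near $x_*$, equal to $P$ on $\mc{O}$.
Let $\Xi \subseteq \mc{C}_{x_*}$ be open and nonempty, and assume:
\begin{enumerate}
\item For each $\zeta \in \Xi$, we are given real germs $\phi_\zeta, \hat{\phi}_\zeta$, equal on $\mc{O}$, with $\phi_\zeta ( x_* ) = 0$ and $d \phi_\zeta ( x_* ) = \zeta$.

\item $\phi_\zeta = \hat{\phi}_\zeta$ as germs, for $n + 1$ linearly independent $\zeta \in \Xi$.

\item For each $\zeta \in \Xi$ and $e \in \ker p ( x_*, \zeta )$, there are smooth germs $a, \hat{a}$ at $( x_*, 0 )$, with $a ( x_*, 0 ) = e$, such that
\[
v := ( \phi_\zeta - s )^m a ( x, s ), \qquad \hat{v} := ( \hat{\phi}_\zeta - s )^m \hat{a} ( x, s )
\]
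satisfy $P v = 0$ and $\hat{P} \hat{v} = 0$, and $v = \hat{v}$ for $x \in \mc{O}$.
\end{enumerate}
Then $P F_0 = E_0 \hat{P}$ near $x_*$, for smooth invertible matrices $E_0, F_0$ equal to $I$ on $\mc{O}$.
\end{theorem}

We call each $( v, \hat{v} )$ in (3) a \emph{pair}.
Since $x_* \in \bar{\mc{O}}$, objects with and without a hat have the same Taylor series at $x_*$.
The proof takes up the rest of this section.

\subsection{The comparison operator}

Call an operator of order at most $m$ \emph{reduced} if it has no $\partial_t^m$ term.
Let $j w$ be the list of all $\partial^\alpha w$ with $| \alpha | \leq m$, other than $\partial_t^m w$.
It takes values in some $\Cx^D$.

We claim that the vectors $j ( \partial_s^l \hat{v} ) ( x_*, 0 )$, over all pairs and all $0 \leq l \leq m$, span $\Cx^D$.
Otherwise, there is a nonzero reduced row operator $L$ with constant coefficients such that $L \hat{v} ( x_*, s ) = O ( s^{m+1} )$ for all pairs.
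Let $L_k$ be its top homogeneous part.
Then
\[
L \hat{v} ( x_*, s ) = \frac{m!}{(m-k)!} ( -s )^{m-k} L_k ( \zeta ) e + O ( s^{m-k+1} ) .
\]
So $L_k ( \zeta ) e = 0$ for all $\zeta$ and $e$, and $L_k = 0$ by Lemma \ref{lem.div}.
This proves the claim.

Taking linear combinations of $( \partial_s^l v, \partial_s^l \hat{v} ) |_{s=0}$, we obtain $( w_i, \hat{w}_i )$, $1 \leq i \leq D$, with
\[
P w_i = 0, \qquad \hat{P} \hat{w}_i = 0, \qquad w_i = \hat{w}_i \text{ on } \mc{O} ,
\]
such that the $j \hat{w}_i ( x_* )$ form a basis of $\Cx^D$, and $\hat{w}_1 ( x_* ), \dots, \hat{w}_N ( x_* )$ form a basis of $\Cx^N$.
Define $F_0$ by $F_0 \hat{w}_i = w_i$ for $i \leq N$, so that $F_0 = I$ on $\mc{O}$.
We replace $\hat{v}$, $\hat{w}_i$, $\hat{P}$ by $F_0 \hat{v}$, $F_0 \hat{w}_i$, $\hat{P} F_0^{-1}$.
This preserves the hypotheses and arranges that $w_i = \hat{w}_i$ for $i \leq N$.
It remains to show that $P = E_0 \hat{P}$.

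There is a unique reduced $N \times N$ operator $R$ with smooth coefficients such that
\begin{equation} \label{eq.R}
R \hat{w}_i = w_i - \hat{w}_i, \qquad 1 \leq i \leq D .
\end{equation}
For each pair, define the \emph{residual}
\begin{equation} \label{eq.r}
r := v - \hat{v} - R \hat{v} .
\end{equation}
Both $R$ and $r$ vanish on $\mc{O}$.
Below, $| R |_k$ refers to the coefficients of $R$.

\subsection{The equation for the residual}

\begin{lemma} \label{lem.good}
For each pair and each $l \geq 0$, we have near $( x_*, 0 )$ that
\[
| P \partial_s^l r | \leq C | R |_{m-1} .
\]
\end{lemma}

\begin{proof}
The coefficient of $\partial_t^m$ in $\hat{P}$ is invertible near $x_*$.
So we can write
\begin{equation} \label{eq.split}
P ( I + R ) = A' + A'' + E_0 \hat{P} ,
\end{equation}
where $A''$ consists of the terms of order greater than $m$, where $A'$ is reduced, and where $E_0$ is a matrix function.

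A term of $P R$ in which $m$ derivatives fall on a coefficient of $R$ has order at most $m$.
Hence $| A'' |_0 \leq C | R |_{m-1}$.
Next, apply \eqref{eq.split} to $\hat{w}_i$.
The left side is $P w_i = 0$ by \eqref{eq.R}, so $A' \hat{w}_i = - A'' \hat{w}_i$.
Since the $j \hat{w}_i$ form a basis, $| A' |_0 \leq C | R |_{m-1}$ as well.
Finally, $P \partial_s^l r = - ( A' + A'' ) \partial_s^l \hat{v}$.
\end{proof}

\subsection{The algebraic step}

Let $\mc{A}$ be the local ring of real smooth germs at $x_*$, with maximal ideal $\mf{m}$.
We say that a complex vector or matrix lies in an ideal if the real and imaginary parts of its entries do.
Let $\mf{I}$ be the smallest ideal that contains
\[
( \partial_s^l r ) ( x, \hat{\phi}_\zeta (x) ), \qquad 0 \leq l \leq m - 1 ,
\]
for all pairs.

\begin{lemma} \label{lem.ideal}
The coefficients of $R$ lie in $\mf{I}$.
\end{lemma}

\begin{proof}
Let $\mf{J}$ be the ideal generated by $\mf{I}$ and the coefficients of $R$.
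The module $\mf{J} / \mf{I}$ is finitely generated.
By Nakayama's lemma, it suffices to show that $\mf{J} = \mf{I} + \mf{m} \mf{J}$.
So let $\ell : \mf{J} \to \R$ be a linear functional that vanishes on $\mf{I} + \mf{m} \mf{J}$; we must show $\ell = 0$.
We extend $\ell$ complex-linearly and entrywise.
It satisfies
\[
\ell ( b g ) = b ( x_* ) \, \ell (g), \qquad b \in \mc{A}, \ g \in \mf{J} .
\]
Let $R_k ( x, \zeta )$ be the symbol of the part of $R$ of order exactly $k$.
Applying $\ell$ to its coefficients gives a matrix polynomial $Y_k ( \zeta )$, of degree less than $m$ in $\zeta_0$.
It is enough to show that every $Y_k$ vanishes.

Fix a pair with $e \neq 0$.
Put $\sigma := \hat{\phi}_\zeta - s$ and $\delta_\zeta := \phi_\zeta - \hat{\phi}_\zeta \in \mf{m}$.
Then
\[
r = ( \sigma + \delta_\zeta )^m a - \sigma^m \hat{a} - R ( \sigma^m \hat{a} ) .
\]
We expand in $\sigma$ at fixed $x$.
For $1 \leq k \leq m$, the coefficient of $\sigma^{m-k}$ lies in $\mf{I}$, that is,
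\begin{equation} \label{eq.taylor}
\delta_\zeta^k \, b_k - \frac{m!}{(m-k)!} R_k ( x, d \hat{\phi}_\zeta ) \, \hat{a} ( x, \hat{\phi}_\zeta ) - \rho_k \in \mf{I} .
\end{equation}
Here $b_k$ is smooth, $b_1 ( x_* ) = m e$, and $\rho_k$ is a linear combination, with smooth coefficients, of the undifferentiated coefficients of $R_{k+1}, \dots, R_m$.

The case $k = 1$ shows that $\delta_\zeta \in \mf{J}$.
Hence $\delta_\zeta^k \in \mf{m} \mf{J}$ for $k \geq 2$.
Now apply $\ell$ to \eqref{eq.taylor} for $k = m, m - 1, \dots, 2$ in turn.
At each step we get $Y_k ( \zeta ) e = 0$ for all $\zeta$ and $e$, so $Y_k = 0$ by Lemma \ref{lem.div}.
For $k = 1$, we then get
\[
Y_1 ( \zeta ) e = \kappa ( \zeta ) e, \qquad \kappa ( \zeta ) := \ell ( \delta_\zeta ) \in \R ,
\]
for all $\zeta \in \Xi$ and $e \in \ker p ( x_*, \zeta )$.

The kernels form a real analytic bundle over the connected manifold $\mc{C}_{x_*}$.
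Thus $Y_1$ acts on all of them by real scalars, and $\kappa$ extends to a momentum.
By (A2), it is linear.
By hypothesis (2), it vanishes at $n + 1$ independent covectors.
Hence $\kappa = 0$, and $Y_1 = 0$ by Lemma \ref{lem.div}.

Finally, $R \hat{w}_i = 0$ for $i \leq N$.
Applying $\ell$ gives $Y_0 \hat{w}_i ( x_* ) = 0$, so $Y_0 = 0$.
\end{proof}

\subsection{The weighted estimate}

By Lemma \ref{lem.ideal}, the coefficients of $R$ are smooth combinations of generators of $\mf{I}$ that come from \emph{finitely many} pairs.
Fix a small $\epsilon > 0$, and then a small ball $\mc{B}$ about $x_*$ on which their phases satisfy $| \hat{\phi}_\zeta | < \epsilon$.
We differentiate these combinations and use Sobolev's inequality in $s$, to obtain
\begin{equation} \label{eq.reverse}
| R |_{m-1}^2 \leq C \sum_r \sum_{l \leq 2m} \int_{-\epsilon}^\epsilon | \partial_s^l r |_{m-1}^2 \, ds \qquad \text{on } \mc{B} .
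\end{equation}
The first sum is over the finitely many residuals, and $| \cdot |_{m-1}$ involves only $x$-derivatives.

Let $\tilde{\psi} := \psi - | x - x_* |^2$, and take $\mc{B}$ small enough that \eqref{eq.energy} holds for $\tilde{\psi}$.
Let $\chi \in C_c^\infty ( \mc{B} )$ equal $1$ where $| x - x_* |^2 \leq \beta$, for some $\beta > 0$.
On the supports of $R$ and $r$ we have $\psi \leq 0$, so on these supports $\tilde{\psi} \leq - \beta$ wherever $\chi \neq 1$.
Apply \eqref{eq.energy} to $\chi \partial_s^l r$, and use Lemma \ref{lem.good} and \eqref{eq.reverse}.
This yields
\[
\big\| e^{\tau \tilde{\psi}} | R |_{m-1} \big\|_{L^2 ( \mc{B} )} \leq \frac{C}{\tau} \big\| e^{\tau \tilde{\psi}} | R |_{m-1} \big\|_{L^2 ( \mc{B} )} + C e^{- \tau \beta} .
\]
We absorb the first term on the right and let $\tau \to \infty$.
It follows that $R = 0$ on $\mc{B} \cap \{ \tilde{\psi} > - \beta \}$, which is a neighbourhood of $x_*$.

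There $A' = A'' = 0$, by the proof of Lemma \ref{lem.good}, so \eqref{eq.split} reads $P = E_0 \hat{P}$.
Comparing the coefficients of $\partial_t^m$ shows that $E_0$ is invertible and equals $I$ on $\mc{O}$.
This proves Theorem \ref{thm.local}. \qed

\section{Global uniqueness} \label{sec.global}

Throughout this section, we assume the hypotheses of Theorem \ref{thm.main}.
By \eqref{eq.gauge}, every gauge map satisfies
\begin{equation} \label{eq.symbols}
p_1 ( x, \Phi^* \eta ) \, F (x) = E (x) \, p_2 ( \Phi (x), \eta ) .
\end{equation}
In particular, $\Phi^* dt$ is nowhere characteristic.
So if the domain is connected and $\Phi$ matches the cones $\Gamma$ at one point, it matches them everywhere.
It then preserves causal curves and rays.

\subsection{Partial equivalences}

\begin{lemma} \label{lem.rigid}
Two gauge maps from $P_1$ to $P_2$ on a connected open set coincide if they agree on a nonempty open subset.
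This uses (A1) only on their domain.
\end{lemma}

\begin{proof}
Otherwise, they agree on a coordinate ball $B$, but not near some $x_0 \in \partial B$ in their domain.
Compose one with the local inverse of the other.
This gives a gauge map $( \Phi, E, F )$ from $P_1$ to itself near $x_0$, trivial on $B$.

There is a nonempty open set of $\zeta \in \mc{C}_{x_0}$ whose rays are transversal to $\partial B$.
For $x$ near $x_0$, short rays through $x$ in such directions enter $B$, so $\Phi$ moves $x$ along each of them.
Two of them with different directions meet locally only at $x$.
Hence $\Phi = \mathrm{id}$ and $P_1 F = E P_1$ near $x_0$.

Now take a local phase $\phi$, with $d \phi \in \mc{C}$ and $d \phi ( x_0 ) = \zeta$.
The transport system $T_0 a = 0$, $T_1 a \in \ran T_0$ is preserved by $a \mapsto F a$.
Since $F a = a$ on $B$, uniqueness along rays gives $F a = a$ near $x_0$.
By Lemma \ref{lem.div}, finitely many such $a$ span $\Cx^N$.
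So $F = I$ and $E = I$ near $x_0$, a contradiction.
\end{proof}

A \emph{partial equivalence} is a gauge map from $P_1$ to $P_2$, defined on an open $P_1$-future set $\mc{O} \supseteq \{ t > T \}$, and trivial on $\{ t > T \}$.
Both $\mc{O}$ and $\mc{O} \cap \mc{W}$ are then connected.

We will use the following observation twice.
Let $y \in \mc{W}$ and $y \leq x$, with $y \neq x$.
Take a future inextendible timelike curve in $\mc{W}$ from $y$, perturbed so as to miss $x$, and let $y^*$ be its last point in $J^- (x)$.
Then $y^* \not\ll x$, and Lemma \ref{lem.regular} shows that
\begin{equation} \label{eq.first}
\text{there are regular segments to $x$ from points of $\mc{W}$ arbitrarily near $y^*$.}
\end{equation}

\begin{lemma} \label{lem.partial}
A partial equivalence $( \Phi, E, F )$ on $\mc{O}$ has the following properties.
\begin{enumerate}
\item $\Phi$ is a diffeomorphism onto a $P_2$-future set $\mc{O}'$.

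\item $\mc{O} \cap \mc{W} = \mc{O}' \cap \mc{W}$, and the gauge map is trivial there.

\item $G_1^+ f = F \cdot ( G_2^+ f ) \circ \Phi$ on $\mc{O}$, for all $f \in \mc{E}' ( \mc{W} )$.

\item For $y \in \mc{W}$ and $x \in \mc{O}$, we have $y \leq_1 x$ if and only if $y \leq_2 \Phi (x)$.

\item If $\gamma$ is $P_1$-regular from $y \in \mc{W}$ to $x \in \mc{O}$, then there is a $P_2$-regular segment $\gamma'$ from $y$ to $\Phi (x)$. It coincides with $\gamma$ near $y$, and it contains $\Phi ( \gamma \cap \mc{O} )$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take a future inextendible $P_2$-causal curve from $\Phi (x)$, and its maximal lift by $\Phi$ from $x$.
If the lift stayed in $\{ t \leq T \}$, it would have an endpoint in $J_1^+ (x) \subseteq \mc{O}$, and it could be continued.
So it enters $\{ t > T \}$, where it equals the curve itself.
Hence the whole curve lies in $\mc{O}'$.
Two points with the same image give two lifts that eventually agree, so the points are equal.

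(2) Apply Lemma \ref{lem.rigid} on $\mc{O} \cap \mc{W}$ to the given gauge map and the trivial one.
Do the same for the inverse on $\mc{O}' \cap \mc{W}$, where $P_2 = P_1$ satisfies (A1).

(3) By (2), the difference $w$ of the two sides satisfies $P_1 w = f - E \cdot f \circ \Phi = 0$.
It vanishes on $\{ t > T \}$, by Assumption \ref{ass.main} and density.
Now use Lemma \ref{lem.unique}.

(4) Let $y \leq_1 x$.
If $y = x$, use (2).
Otherwise, \eqref{eq.first} and Proposition \ref{prop.waves} give sources $f$, supported arbitrarily near $y^*$, with $x \in \supp G_1^+ f$.
By (3), $\Phi (x) \in J_2^+ ( \supp f )$.
Since $\leq_2$ is closed, $y \leq_2 y^* \leq_2 \Phi (x)$.
The converse is symmetric.

(5) Prolong $\gamma$ slightly to a regular segment that ends at $x^+$.
Then $y \not\ll_1 x^+$.
Applying (4) to points just in the future of $y$ gives $y \not\ll_2 \Phi ( x^+ )$.
Now follow $\gamma$ from $y$ to a nearby point $y'$, then a $P_2$-causal curve from $y'$ to $\Phi (x)$, which exists by (4), and then the image of the prolongation.
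By Lemma \ref{lem.regular}, the part $\gamma'$ of this curve from $y$ to $\Phi (x)$ is regular.
If $z \in \gamma \cap \mc{O}$, then $y \leq_2 \Phi (z) \leq_2 \Phi (x)$, so $\Phi (z) \in \gamma'$.
\end{proof}

\subsection{Extension past a boundary point}

\begin{proposition} \label{prop.extend}
Let $( \Phi, E, F )$ be a partial equivalence on $\mc{O}$.
Suppose $x_* \in I_1^+ ( \mc{W} ) \setminus \mc{O}$ and $\psi$ satisfy \eqref{eq.touch}, with $Z := \mc{M} \setminus \mc{O}$.
Then it extends to a partial equivalence on $\mc{O} \cup I_1^+ (z)$, for all $z \ll_1 x_*$ close enough to $x_*$.
\end{proposition}

\begin{proof}
Since $\psi$ increases along causal curves, $J_1^+ ( x_* ) \setminus \mc{O} = \{ x_* \}$.
By (C1), for every neighbourhood $\mc{B}$ of $x_*$,
\begin{equation} \label{eq.cap}
J_1^+ (z) \setminus \mc{O} \subset \mc{B} \qquad \text{for all $z$ close enough to $x_*$.}
\end{equation}
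It therefore suffices to find a gauge map near $x_*$ that agrees with the given one on $\mc{O}$.

\emph{Step 1: $\Phi$ has a limit at $x_*$.}
By \eqref{eq.first} and Lemma \ref{lem.regular}, there are a nonempty open conic set $\Xi \subseteq \mc{C}_{x_*}$ and times $t_- < t ( x_* ) < t_+$ with the following property.
For $\zeta \in \Xi$, the ray $\gamma_\zeta$ through $( x_*, \zeta )$, taken over $[ t_-, t_+ ]$, is regular and starts at a point $y_\zeta \in \mc{W}$.
It ends in $\mc{O}$, so Lemma \ref{lem.partial}(5) provides a segment $\gamma_\zeta'$.

The continuations of $\gamma_\zeta$ and $\gamma_\zeta'$ agree at late times.
So for two different directions, the segments $\gamma_\zeta'$ lie on different rays.
Being regular, they have at most one common point.

Let $x \in \mc{O}$ tend to $x_*$.
Take ray segments through $x$, over $[ t_-, t_+ ]$, that converge to $\gamma_\zeta$.
They are regular.
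The corresponding $P_2$-segments contain $\Phi (x)$, and they converge to $\gamma_\zeta'$, since their initial data and final times do.
Hence $\Phi (x)$ stays in a compact set, and all its accumulation points lie on every $\gamma_\zeta'$.
Thus $\Phi (x)$ converges to a point $x_*'$ common to all the $\gamma_\zeta'$.
The same argument with a slightly larger $t_-$ shows that $t ( x_*' ) > t_-$.

\emph{Step 2: $\Phi$ extends smoothly.}
Choose a timelike curve in $\mc{W}$ through $y_\zeta$, and let $\phi_\zeta$, $\phi_\zeta'$ be its arrival functions for $P_1$, $P_2$.
They are smooth near $x_*$ and $x_*'$, respectively, and vanish at these points.
We scale the parameter of the curve so that $d \phi_\zeta ( x_* ) = \zeta$, and we set $\zeta' := d \phi_\zeta' ( x_*' )$.
By Lemma \ref{lem.partial}(4),
\begin{equation} \label{eq.phases}
\phi_\zeta = \phi_\zeta' \circ \Phi \qquad \text{on } \mc{O} .
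\end{equation}

By Step 1, the direction of $\zeta'$ is a continuous injective function of the direction of $\zeta$.
This function is open, by invariance of domain.
By Lemma \ref{lem.convex}, we can thus choose $n + 1$ independent $\zeta$ for which the $\zeta'$ are also independent.
Their phases are coordinates near $x_*$ and $x_*'$.
Imposing \eqref{eq.phases} for these $\zeta$ defines a local diffeomorphism near $x_*$.
It agrees with $\Phi$ on $\mc{O}$, and we again call it $\Phi$.

\emph{Step 3: $F$ and $E$ extend smoothly.}
By \eqref{eq.symbols} and continuity, the polynomials $\det p_1 ( x_*, \Phi^* \eta )$ and $\det p_2 ( x_*', \eta )$ are proportional.
So $P_2$ satisfies (A1) at $x_*'$.

For $\zeta \in \Xi$ and $e \in \ker p_1 ( x_*, \zeta )$, Proposition \ref{prop.waves} gives sources $f_s$ near $y_\zeta$ such that
\[
G_1^+ f_s = ( \phi_\zeta - s )_+^m \, a \ \text{ near } x_*, \qquad G_2^+ f_s = ( \phi_\zeta' - s )_+^m \, a' \ \text{ near } x_*' .
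\]
By Lemma \ref{lem.partial}(3),
\begin{equation} \label{eq.amp}
a ( x, s ) = F (x) \, a' ( \Phi (x), s ) \qquad \text{for } x \in \mc{O}, \ s \leq \phi_\zeta (x) .
\end{equation}
By Lemma \ref{lem.div}, the vectors $e = a ( x_*, 0 )$ span $\Cx^N$, and so do the vectors $e' = a' ( x_*', 0 )$.
Choose $N$ waves for which the $e'$ form a basis.
Then \eqref{eq.amp}, at $s = \phi_\zeta (x)$, defines a smooth extension of $F$.
By continuity, $F ( x_* ) e' = e$ for all waves, so $F ( x_* )$ is invertible.
Finally, \eqref{eq.symbols} with $\eta = dt$ defines a smooth invertible extension of $E$.

Define $\hat{P}$ near $x_*$ by $\hat{P} ( F \cdot u \circ \Phi ) := E \cdot ( P_2 u ) \circ \Phi$, and put $\hat{\phi}_\zeta := \phi_\zeta' \circ \Phi$.
Then $\hat{P} = P_1$ on $\mc{O}$, and hypotheses (1) and (2) of Theorem \ref{thm.local} hold.

\emph{Step 4: Smooth waves.}
Fix a wave from Step 3, and drop the subscript $\zeta$.
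The smooth functions $u := ( \phi - s )^m a$ and $u' := ( \phi' - s )^m a'$ solve their homogeneous equations where $\phi > s$ and $\phi' > s$, respectively.
With cutoffs $\chi$, $\chi'$ equal to $1$ near $x_*$, $x_*'$, and of small enough support, set
\[
v' := u' - G_2^- ( \chi' P_2 u' ), \qquad \hat{v} := F \cdot v' \circ \Phi, \qquad v := \hat{v} - G_1^- ( \chi P_1 \hat{v} ) .
\]
These are smooth in $( x, s )$, and $\hat{P} \hat{v} = P_1 v = 0$ on a neighbourhood $\mc{B}$ of $x_*$.

Since $\phi'$ is nondecreasing along causal curves, $v' = u'$ where $\phi' > s$.
Since $P_1 \hat{v}$ vanishes on the future set $\mc{O}$, we have $v = \hat{v}$ on $\mc{O}$.
So on $\mc{B} \cap \{ \phi > s \}$, the function $v - u$ is annihilated by $P_1$, and by \eqref{eq.amp} it vanishes in $\mc{O}$.
By \eqref{eq.cap} and Lemma \ref{lem.unique}, $v = u$ where $\phi > s$, in a neighbourhood of $x_*$ that does not depend on $s$.

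By Taylor's formula, $v$ and $\hat{v}$ are therefore smooth multiples of $( \phi - s )^m$ and $( \hat{\phi} - s )^m$, with amplitude $e$ at $( x_*, 0 )$.
This is hypothesis (3) of Theorem \ref{thm.local}.
That theorem provides $E_0$ and $F_0$, and $( \Phi, E_0 E, F_0 F )$ is the required gauge map near $x_*$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}

Consider all partial equivalences with domain inside $I_1^+ ( \mc{W} )$.
The trivial one on $\{ t > T \}$ is an example.
The intersection of any two domains is connected, so by Lemma \ref{lem.rigid} they combine into a largest one, with domain $\mc{O}$.

If $\mc{O} \neq I_1^+ ( \mc{W} )$, then Lemma \ref{lem.touch} and Proposition \ref{prop.extend} produce a larger one.
Hence $\mc{O} = I_1^+ ( \mc{W} )$.
By Lemma \ref{lem.partial}, the gauge map is trivial on $\mc{W}$, and $\Phi$ is a diffeomorphism onto a future set that contains $\mc{W}$ and lies in $J_2^+ ( \mc{W} )$.
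Since $\mc{W}$ is open, this set is $I_2^+ ( \mc{W} )$. \qed

\section{Conclusion} \label{sec.concl}

\subsection{Cauchy data and scattering}

\begin{proof}[Proof of Corollary \ref{cor.cauchy}]
Suppose first that the Cauchy data sets agree.
Given a global solution for $P_1$, replace it in $\Omega$ by a solution for $P_2$ with the same Cauchy data.
The result is a distributional solution for $P_2$, unchanged outside $\Omega$.
By uniqueness in the Cauchy problem, the scattering operators agree.
So we may assume the latter.

Choose $T$ with $\bar{\Omega} \subset \{ t < T \}$.
Take a tube of parallel timelike lines in the region where the coefficients are constant.
Place it so far away that it misses $J_1^+ ( \bar{\Omega} ) \cap \{ t \leq T + 1 \}$.
Let $\mc{W}$ be its union with $\{ t > T \}$.
Then $I_j^+ ( \mc{W} )$ contains a half-space $\{ t < - T' \}$, so it is all of $\R^{1+n}$.

If $f$ is supported in $\{ t > T \}$, then $G_1^+ f = G_2^+ f$.
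Now let $f$ be supported in the part of the tube with $t < T + 1$.
Then $G_1^- f$ vanishes near $\bar{\Omega}$, so it equals $G_2^- f$.
The homogeneous solutions $G_j^+ f - G_j^- f$ thus agree for $t \ll 0$, and hence for $t > T$.
By a partition of unity, Assumption \ref{ass.main} holds, and Theorem \ref{thm.main} applies.
The gauge map is trivial outside $\Omega$ by Lemma \ref{lem.rigid}.
\end{proof}

\subsection{Hidden momenta}

A hidden momentum allows solutions to be extended to one more variable $x^{n+1}$, through the equation $\partial_{n+1} u = Y ( \partial ) u$.
Restricting them to a graph $x^{n+1} = \chi (x)$ produces an invisible perturbation.
The algebra behind this is related to the determinantal representations of varieties of higher codimension in \cite{KS, SV}.

\begin{proof}[Proof of Theorem \ref{thm.sharp}]
That (1) implies (2) is a case of Corollary \ref{cor.cauchy}.
Conversely, let $\kappa$ be a hidden momentum, with matrix $Y$.

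\emph{Step 1: All real sheets.}
The nonzero real zeros of $h = \det p$ form $m N$ smooth sheets $\zeta_0 = \lambda_j ( \xi )$.
On each of them, the range of $M = h p^{-1}$ is the line $\ker p$.
Take $a, b$ as in \eqref{eq.rational}.
Since $h$ is irreducible, $b \neq 0$ on a dense subset of each sheet.
So $Y$ acts on all these lines by a smooth scalar, homogeneous of degree one, which we still call $\kappa$.
The polynomial $a \bar{b} - \bar{a} b$, where the bar conjugates coefficients, vanishes on $\mc{C}$, and hence on $\{ h = 0 \}$.
Thus $\kappa$ is real on all the sheets.

\emph{Step 2: The perturbation.}
Let $\chi \in C_c^\infty ( \R^{1+n} )$ be real and nonzero, with small gradient.
Define
\[
D_* := ( I + Y ( d \chi ) )^{-1} Y ( \partial ), \qquad D_k := \partial_k - ( \partial_k \chi ) D_*, \qquad P_\chi := \sum_{|\alpha| = m} p_\alpha D_0^{\alpha_0} \cdots D_n^{\alpha_n} .
\]
Then $P_\chi = P_0$ outside $\supp \chi$.
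For a real zero $\zeta \neq 0$ of $h$ and $e \in \ker p ( \zeta )$, put
\begin{equation} \label{eq.plane}
u_\zeta := \exp \big( i \zeta \cdot x + i \kappa ( \zeta ) \chi (x) \big) \, e .
\end{equation}
We compute $Y ( \partial ) u_\zeta = i \kappa ( I + Y ( d \chi ) ) u_\zeta$.
Hence $D_* u_\zeta = i \kappa u_\zeta$ and $D_k u_\zeta = i \zeta_k u_\zeta$, so that $P_\chi u_\zeta = 0$.

Scaling $\zeta$ shows that $\zeta + \kappa ( \zeta ) \, d \chi$ is characteristic for $P_\chi$.
Given a unit $\xi'$, we can solve $\xi + \kappa ( \zeta ) \nabla \chi = \xi'$ on each sheet, by the contraction principle; here $\nabla$ is the spatial gradient.
This gives $m N$ real characteristic roots $\lambda_j ( \xi' ) + O ( | d \chi | )$ over $\xi'$.
They are distinct, so $P_\chi$ is strictly hyperbolic.

Outside $\supp \chi$, the function \eqref{eq.plane} is a plane wave for $P_0$.
By superposition, the evolutions of $P_\chi$ and $P_0$ across $\supp \chi$ agree on Cauchy data with Fourier transform in $C_c^\infty ( \R^n \setminus 0 )$.
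Such data are dense in the energy space, so the scattering operators agree.

\emph{Step 3: It is not a gauge.}
Suppose there is a gauge map from $P_\chi$ to $P_0$ that is trivial outside a compact set.
Such a $\Phi$ is proper, hence a diffeomorphism, so the direction of the gauge map is immaterial.
By Lemma \ref{lem.unique}, $u_\zeta = \exp ( i \zeta \cdot \Phi ) F e$.
Scaling $\zeta$ again, we obtain
\[
\kappa ( \zeta ) \chi (x) = \zeta \cdot ( \Phi (x) - x ) .
\]
At a point where $\chi \neq 0$, this says that $\kappa$ is linear, a contradiction.
So (2) fails.

\emph{Step 4: An example.}
Let $n = 3$, let $\mathsf{s}_1, \mathsf{s}_2, \mathsf{s}_3$ be the Pauli matrices, and set
\[
Y ( \zeta ) := \sum_{k=1}^3 \xi_k \mathsf{s}_k, \qquad q := \xi_1^2 + 2 \xi_2^2 + 3 \xi_3^2, \qquad p ( \zeta ) := ( \zeta_0^2 - q ) I - 2 \zeta_0 Y ( \zeta ) .
\]
The roots of $\det p$ are the four distinct real numbers $\pm | \xi | \pm \sqrt{ | \xi |^2 + q }$.
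The quadrics $| \xi |^2$ and $| \xi |^2 + q$ are irreducible and not proportional.
So the four roots are conjugate over $\Cx ( \xi )$, and $\det p$ is irreducible.
On the fastest cone, $Y$ acts on $\ker p$ by $\kappa = | \xi |$.
This is not a linear function of $\xi$ and $\zeta_0 = | \xi | + \sqrt{ | \xi |^2 + q }$, so it is a hidden momentum.
\end{proof}

\subsection{Application to Lorentzian manifolds}

We end with the setting of \cite{JS}.
Let $g_1, g_2$ be Lorentzian metrics on $\mc{M}$ for which the level sets of $t$ are spacelike Cauchy hypersurfaces, and let
\[
P_j := \square_{g_j} + \nabla_{\mc{X}_j} + V_j .
\]
Let $\mc{U} := \R \times \omega$, where $\omega \subset \Sigma$ is a relatively compact domain with nonempty smooth boundary.
Assume that $\partial_t$ is timelike outside $\mc{U}$.
Let $\Lambda_j$ be the Dirichlet-to-Neumann map on $\partial \mc{U}$, for solutions that vanish in the far past.

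\begin{corollary} \label{cor.lor}
Suppose $P_1 = P_2$ on $\mc{W} := ( \mc{M} \setminus \bar{\mc{U}} ) \cup \{ t > T \}$.
Suppose also that the only smooth solution in $\mc{U} \cap \{ t > T \}$ with zero Cauchy data on $\partial \mc{U}$ is zero.
If $\Lambda_1 = \Lambda_2$, then the conclusion of Theorem \ref{thm.main} holds.
If moreover $\mc{X}_j = 0$ and $V_j = 0$, then $g_1 = \Phi^* g_2$.
\end{corollary}

\begin{proof}
Let $f \in C_c^\infty ( \mc{M} \setminus \bar{\mc{U}} )$.
Replace $G_1^+ f$ in $\mc{U}$ by the forward solution for $P_2$ with the same Dirichlet data.
Since $\Lambda_1 = \Lambda_2$, the result is $G_2^+ f$.
So $G_1^+ f - G_2^+ f$ vanishes outside $\mc{U}$, and then, by hypothesis, for $t > T$.
Sources in $\{ t > T \}$ give equal waves in any case.
Thus Theorem \ref{thm.main} applies.

For the last claim, \eqref{eq.gauge} with $u = 1$ gives $\square_{g_1} F = 0$, so $F = 1$ by Lemma \ref{lem.unique}.
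Then $\square_{g_1} = E \, \square_{\Phi^* g_2}$.
The principal parts give $\Phi^* g_2 = E g_1$, and the first-order parts give $( n - 1 ) \, d E = 0$.
Hence $E = 1$.
\end{proof}

The last paragraph of this proof applies equally in Corollary \ref{cor.cauchy}.
The unique continuation hypothesis of Corollary \ref{cor.lor} concerns only the known, late part of the spacetime.
It holds, for example, if the observability inequalities of \cite{JS} apply there.
No curvature bound is needed in the region to be recovered.
Some restriction to a causally accessible region is necessary; see also \cite{OS}.

\end{document}
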